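\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\partial}
\newcommand{\tl}{\tilde}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Jacobian rigidity]{Renormalization in the H\'enon family:\\
Jacobian rigidity of the Cantor attractor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider strongly dissipative analytic H\'enon-like diffeomorphisms
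$$F:(x,y)\mapsto (f(x)-\eps(x,y),x)$$
at the accumulation of period doubling. Lyubich and Martens proved that the average Jacobian $b_F$ is a topological invariant. We prove that it is a complete smooth invariant of the Cantor attractor: two attractors are smoothly conjugate if and only if their average Jacobians agree. This is the Jacobian Rigidity Conjecture. It follows that every topological conjugation is smooth on the attractor. The conjugation is of class $C^{1+\alpha_*}$ for a universal exponent $0.62<\alpha_*<0.69$, and this exponent is optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Renormalization of dissipative period doubling cascades in the plane goes back to Collet, Eckmann and Koch \cite{CEK} and to Gambaudo, van Strien and Tresser \cite{GST}. An infinitely renormalizable H\'enon-like map $F$ has a Cantor attractor $\OO_F$, on which it acts as the adding machine. De Carvalho, Lyubich and Martens \cite{CLM} found that this attractor is not rigid: the average Jacobian $b_F$ is an obstruction to smooth conjugacy. Lyubich and Martens \cite{LM1} then proved that $b_F$ is even a topological invariant.

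Problem III of \cite{LM1} asks whether $b_F$ is the only obstruction, and whether the attractor is rigid within a topological class. The affirmative answer to the first question is known as the \emph{Jacobian Rigidity Conjecture}, see \cite{GJM}, \cite{MPW}. The closest results are the probabilistic rigidity of \cite{LM2}, which concerns almost every point of the attractor, and the rigidity of area-preserving maps \cite{GJM}. The difficulty lies in the exceptional points. The set $\OO_F$ is not contained in a smooth curve \cite{CLM}, and its geometry is unbounded for almost every value of $b_F$ \cite{HLM}.

We answer both questions (\S\ref{secrigid}):
\begin{quote}\em
If $b_F=b_{\tl F}$, then the conjugation $\OO_F\to\OO_{\tl F}$ which matches the tips extends to a $C^{1+\alpha_*}$ diffeomorphism. Every topological conjugation between two infinitely renormalizable maps is of class $C^{1+\alpha_*}$ on the Cantor attractor.
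\end{quote}
So a topological conjugation preserves the whole smooth structure of the attractor, and not just the number $b_F$. Many different topological classes share this structure, since there are infinitely many moduli of stability \cite{HMT}. We also prove that $\alpha_*$ cannot be improved (\S\ref{secopt}). In particular, the conjugation is in general not $C^2$. The exponent is
$$
\alpha_*=\frac{\ln\theta}{\ln\sigma}-1\in(0.62,\,0.69),
$$
where $\sigma=0.3995\dots$ is the universal scaling factor and $-\theta\approx-0.22$ is the second eigenvalue of the operator that renormalizes the logarithm of the Jacobian.

In dimension one, any exponential rate of convergence of renormalization gives rigidity. Here it does not suffice. Near the tip, each renormalization step magnifies the shear of a conjugation by $1/\sigma$, so the renormalizations must converge faster than $\sigma^n$. In the coordinates of \cite{CLM} there are two modes which decay exactly like $\sigma^n$. We remove them by a change of coordinates (\S\ref{secnormal}) and show that what remains decays like $\theta^n$ (\S\ref{secrate}). The derivative of the conjugation is then built from a linear recursion, which applies equally to the chords of $\OO_F$ (\S\S\ref{secchords},\ref{secrigid}). The inequality $\theta<\sigma$, and a similar bound for the unimodal renormalization, are quantitative facts. They are derived in the first appendix from Lanford's enclosure of the fixed point \cite{La}, by a short explicit computation.

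\begin{rem}
The link between the stable spectrum and the smoothness of one-dimensional conjugations is due to Rand \cite{R}. A competition between the rate of convergence and the scaling also appears in \cite{GJM}. The description of the linearized renormalization as a transfer operator comes from \cite{CCR} and \cite{JMS}. The eigenvalues produced by changes of coordinates are classical, see \cite{V}.
\end{rem}

\section{Preliminaries}\label{prelim}

Let $\II_\Omega(\bar\eps)$ be the class, introduced in \cite{CLM}, of infinitely period doubling renormalizable maps $F(x,y)=(f(x)-\eps(x,y),x)$. Here $f$ is unimodal with a non-degenerate critical point, $f$ and $\eps$ are holomorphic on a complex neighborhood $\Omega$ of the dynamical square, and $|\eps|\le\bar\eps$, with $\bar\eps$ small. We write $\II$ for the set of those maps in this class which are diffeomorphisms onto their image. The renormalization is
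$$
RF=\La\circ H\circ F^2\circ H^{-1}\circ\La^{-1},\qquad H(x,y)=(f(x)-\eps(x,y),y),
$$
where $\La$ applies one affine map to both coordinates. We use the following results.

\begin{itemize}
\item[(P1)] \cite[\S4]{CLM} The map $F_*(x,y)=(f_*(x),x)$, where $f_*$ is the unimodal fixed point, is a hyperbolic fixed point of $R$. Its stable manifold has codimension one and consists of the infinitely renormalizable maps. For $F\in\II$, $R^nF\to F_*$ exponentially fast on a complex neighborhood of the dynamical square.
\item[(P2)] \cite[\S\S5--7]{CLM} Each $F\in\II$ has an invariant Cantor set $\OO_F$, on which it is conjugate to the dyadic adding machine. The nested renormalization pieces shrink to the \emph{tip} $\tau_F\in\OO_F$. The \emph{average Jacobian} is $b_F=\exp\int\ln|\det DF|\,d\mu<1$, where $\mu$ is the invariant measure of $\OO_F$.
\item[(P3)] \cite[\S9]{CLM} For $F\in\II$ there is no continuous invariant line field on $\OO_F$.
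\item[(P4)] \cite[Theorems 5.1 and 8.3]{LM1} Let $F,\tl F\in\II$ be topologically conjugate in the sense of \cite[\S5]{LM1}, that is, on forward invariant relative neighborhoods of their global attractors. Then $b_F=b_{\tl F}$, and the conjugation maps $\tau_F$ into the full orbit of $\tau_{\tl F}$.
\end{itemize}
For $F,\tl F\in\II$ we denote by $h:\OO_F\to\OO_{\tl F}$ the unique conjugation with $h(\tau_F)=\tau_{\tl F}$.

In a suitable affine coordinate $f_*$ is the even function $g(x)=G(x^2)$ with
$$
g(0)=1,\qquad g(g(\la x))=\la g(x),\qquad \la=g(1)=-\sigma=-0.399535\dots
$$
Its dynamical interval is $I=[\la,1]$. For $x\in[-1,1]$ let $\psi(x)\in(0,1]$ solve $g(\psi(x))=\la x$. Then
$$
\psi(g(x))=g(\la x),\qquad \psi(1)=1,\qquad g'(1)=1/\la,\qquad \psi'(1)=\sigma^2 .
$$
The maps $\la x$, $\psi(x)$ and $g(\la x)$ send $[-1,1]$ into itself, with derivatives bounded by $\sigma$, $0.23$ and $0.5$ respectively. Hence they map a small complex $\epsilon$-neighborhood $U$ of $[-1,1]$ compactly into itself. We shrink $U$ finitely many times without comment, so that Cauchy estimates apply. In the plane we use the maximum norm. The notation $Q_1\lesssim Q_2$ means $Q_1\le CQ_2$, where $C$ depends only on the maps under consideration.

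\begin{defn}
Let $F_n(x,y)=(f_n(x,y),x)$, $n\ge n_0$, be real symmetric holomorphic maps on $U^2$ with $f_n\to g(x)$ exponentially fast. Put $\tau=(1,0)$ and $\la_n=f_n(\tau)$. Let $X_n(x,y)$ be the solution, close to $\psi(x)$, of $f_n(X_n,\la_ny)=\la_nx$, and let
$$
\phi^n_v=(X_n,\la_ny),\qquad \phi^n_c=F_n\circ\phi^n_v=(\la_nx,X_n).
$$
The sequence is a \emph{tower} if $\phi^n_v$ conjugates $F_{n+1}$ to $F_n^2$, that is,
\begin{equation}\label{tower}
f_{n+1}=\la_n^{-1}\,f_n\circ F_n\circ\phi^n_c .
\end{equation}
\end{defn}

Note that $\phi^n_v(\tau)=\tau$. For large $n$ both branches are $0.41$-contractions of $U^2$. They define Cantor sets
$$
\OO_n=\phi^n_v(\OO_{n+1})\sqcup\phi^n_c(\OO_{n+1}),
$$
which lie close to $I\times I$. A point of $\OO_n$ has an \emph{address} $w_nw_{n+1}\ldots\in\{v,c\}^{\mathbb N}$, and $F_n$ acts on addresses as the adding machine. We speak of a \emph{tower of $F$} if $F_n$ near $\OO_n$ is analytically conjugate to $F^{2^n}$ near the $n$th piece of $\OO_F$, with $\tau$ corresponding to $\tau_F$.

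\begin{lem}
Every $F\in\II$ has a tower.
\end{lem}

\begin{proof}
The tip of $R^nF$ is the limit of a composition of contractions which converge exponentially fast. So the tips converge exponentially fast. Apply to both coordinates of $R^nF$ the affine map which moves the tip to $\tau$. Then $(\La\circ H)^{-1}$ takes the form $\phi^n_v$, and (\ref{tower}) holds near $I\times I$. On $U^2$, the right side of (\ref{tower}) involves only the values of $f_n$ near $I\times I$. This extends $f_{n+1}$, and the exponential convergence, to $U^2$.
\end{proof}

From now on $t_n=b_F^{2^n}$, so that $t_{n+1}=t_n^2$. The next lemma is a complex version of the distortion estimate in \cite{CLM}.

\begin{lem}\label{jac}
In a tower of $F$, for large $n$,
$$\det DF_n=-\di_yf_n=t_ne^{\ell_n},$$
where the $\ell_n$ are holomorphic and uniformly bounded on $U^2$. Moreover,
\begin{equation}\label{ell}
\ell_{n+1}=\ell_n\circ\phi^n_v+\ell_n\circ\phi^n_c+\Theta_n,\qquad
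\Theta_n=\ln\frac{\di_xf_n\circ F_n\circ\phi^n_c}{\di_xf_n\circ\phi^n_v}.
\end{equation}
\end{lem}

\begin{proof}
Let $J_n=\det DF_n$. Since $\det D\phi^n_v=\la_n^2/(\di_xf_n\circ\phi^n_v)$, the chain rule gives
$$J_{n+1}=(J_n\circ\phi^n_v)\,(J_n\circ\phi^n_c)\,e^{\Theta_n}.$$
The $\Theta_n$ and their derivatives are uniformly bounded. Long compositions of branches map $U^2$ close to $\OO_{n_0}$, where $J_{n_0}\ne0$. So $J_n$ has no zeros in $U^2$ for large $n$, and it is positive at real points. Now
$$\sup\|D\ln J_{n+1}\|\le0.82\sup\|D\ln J_n\|+C,$$
so $\ln J_n$ has uniformly bounded oscillation. Its average over $\OO_n$ is $\ln t_n$.
\end{proof}

In particular, $\di_yf_n$, $\di_yX_n$ and $\di_y\Theta_n$ are $O(t_n)$.

\section{Normal towers}\label{secnormal}

Let $f^0_n(x)=f_n(x,0)$ and $\La_n=\la_{n_0}\cdots\la_{n-1}$, so that $|\La_n|\asymp\sigma^n$. By (\ref{tower}),
\begin{equation}\label{oneD}
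f^0_{n+1}(x)=\la_n^{-1}f^0_n(f^0_n(\la_nx))+O(t_n).
\end{equation}
The preimage of $\tau$ in $\OO_n$ lies on the line $x=0$, so $f^0_n(0)=1+O(t_n)$. Differentiating (\ref{oneD}) and using $|g'(1)|>2$ gives $|Df^0_n(0)|\le\frac12|Df^0_{n+1}(0)|+O(t_n)$. Hence $Df^0_n(0)=O(t_n)$. For $j=2,3$ it follows that
$$
D^jf^0_{n+1}(0)=\la_n^{j-1}\,Df^0_n(1)\,D^jf^0_n(0)+O(t_n).
$$
Together with (\ref{ell}), this shows that the vector
$$
\omega_n=\Big(\frac{D^3f^0_n(0)}{D^2f^0_n(0)},\ \di_y\ell_n(\tau)\Big)
$$
satisfies $\omega_{n+1}=\la_n\omega_n+O(t_n)$. Therefore
$$
\omega_n=\La_n\omega_\infty+O(t_n)
$$
for some $\omega_\infty\in\mathbb R^2$. These are the two slow modes. The tower is \emph{normal} if $\omega_\infty=0$.

\begin{prop}\label{normal}
Every $F\in\II$ has a normal tower.
\end{prop}

We will replace the coordinate $y$ by a nearby function. The next lemma supplies one of the two corrections.

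\begin{lem}\label{zeta}
There are uniformly bounded holomorphic functions $\zeta_n$ on $U^2$ such that $\zeta_{n+1}=\la_n^{-2}\zeta_n\circ\phi^n_v$, $\zeta_n(\tau)=0$, and the limits
$$\kappa_1=\lim\di_x\zeta_n(\tau)\neq0,\qquad \kappa_2=\lim\di^2_y\zeta_n(\tau)$$
exist.
\end{lem}

\begin{proof}
Let $\chi_k=\di_xX_k(\tau)$. The ratio $\chi_k/\la_k^2$ tends to $1$ exponentially fast. The recursion $\la_k\nu_k=\di_yX_k(\tau)+\chi_k\nu_{k+1}$ has a solution $\nu_k=O(t_k)$, given by a convergent series. Put $\zeta^k=x-1-\nu_ky$. Then $\zeta^k\circ\phi^k_v$ and $\chi_k\zeta^{k+1}$ have the same linear part at $\tau$. The second derivatives of $X_k$ that involve $y$ are $O(t_k)$. Hence
$$
|\zeta^k(\phi^k_vz)|\le(|\chi_k|+C|z-\tau|)\,|\zeta^{k+1}(z)|+Ct_k|z-\tau|^2 .
$$
The composition $\phi^k_v\circ\dots\circ\phi^{n-1}_v$ maps $U^2$ into an $O(\sigma^{n-k})$-neighborhood of $\tau$. Iterating the inequality, we see that
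$$
\zeta_n=\La_n^{-2}\,\zeta^{n_0}\circ\phi^{n_0}_v\circ\dots\circ\phi^{n-1}_v
$$
is uniformly bounded. Finally, $\di_x\zeta_n(\tau)=\prod_{k<n}\chi_k/\la_k^2$ and $\di_y^2\zeta_{n+1}(\tau)=\di_y^2\zeta_n(\tau)+O(t_n)$.
\end{proof}

\noindent{\it Proof of Proposition \ref{normal}.}
For real $c_1,c_2$ let
$$Y_n=y+\La_n(c_1y^2+c_2\zeta_n).$$
Then $Y_n\circ\phi^n_v=\la_nY_{n+1}$ and $Y_n(\tau)=0$. Divide $Y_n$ by the constant $Y_n(F_n\tau)=1+O(\sigma^n)$, keep the same notation, and put
$$
Q_n=(Y_n\circ F_n,\,Y_n)=\id+O(\sigma^n),\qquad \hat F_n=Q_n\circ F_n\circ Q_n^{-1}.
$$
The map $Q_n$ fixes $\tau$, and the second component of $\hat F_n$ is $x$. The map $Q_n\circ\phi^n_v\circ Q_{n+1}^{-1}$ conjugates $\hat F_{n+1}$ to $\hat F_n^2$, and its second component is a multiple of $y$. So $(\hat F_n)$ is a tower of $F$, for large $n$.

It remains to compute $\hat\omega_n$. Up to $O(t_n)$, the first component of $Q_n$ is $q_n(x)=Y_n(f^0_n(x),x)$, and $\hat f^0_n=q_n\circ f^0_n\circ q_n^{-1}$. We have $q_n(0)=O(t_n)$, $q_n'(0)\to1$, and
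$$
q_n''(0)=\La_n\big(2c_1+\kappa_2c_2+\kappa_1g''(0)c_2+o(1)\big).
$$
The conjugation therefore subtracts $3q_n''(0)+o(\sigma^n)$ from the first entry of $\omega_n$. Next,
$$
\hat\ell_n\circ Q_n=\ell_n+\ln\det DQ_n\circ F_n-\ln\det DQ_n,
$$
where $\det DQ_n=q_n'(x)\,\di_yY_n+O(t_n)$. Differentiating with respect to $y$ at $\tau$ shows that the second entry of $\omega_n$ decreases by $\La_n(2c_1+\kappa_2c_2+o(1))$. Since $\kappa_1g''(0)\ne0$, we can choose $c_1,c_2$ so that $\hat\omega_n=o(\sigma^n)$.
\qed

\section{The rate of convergence}\label{secrate}

Consider the transfer operators
$$
L_jV(x)=\la^jV(\la x)+\psi'(x)^jV(\psi(x)),\qquad j=0,-1,
$$
and fix $r=0.213$. The following proposition is proved in the first appendix. It defines $\theta$, and hence $\alpha_*$.

\begin{prop}\label{gap}
Let $L_0$ and $L_{-1}$ act on $C^4(I)$. In the region $|z|\ge r$ each of them has exactly two spectral values, and these are simple eigenvalues. For $L_0$ they are $2$ and $-\theta$, where $r<\theta<0.225$. For $L_{-1}$ they are $1$ and the Feigenbaum constant $\delta>1$.
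\end{prop}

The operator $L_0$ is compact on the bounded holomorphic functions on $U$, and its generalized eigenvectors there restrict to $C^4(I)$. Polynomials are dense in $C^4(I)$, so for some polynomial the iterates, taken modulo constants, decay exactly like $\theta^n$. Hence $-\theta$ is also a simple eigenvalue on the holomorphic space. Let $u_*$ be a real eigenfunction.

Let $v_*=G^{-1}$. It satisfies $v_*\circ\psi=\sigma^2v_*$, and this equation extends it to $U$. The universal function of \cite{CLM} is $a_*=v_*'/(v_*'\circ g)$. The next theorem sharpens the universality theorem \cite[Theorem 7.9]{CLM}.

\begin{thm}\label{rate}
In a normal tower there is $\gamma\in\mathbb R$ such that, on $U^2$,
$$
f_n=g(x)+O(r^n),\qquad \ell_n=\ln a_*(x)+\gamma\,(-\theta)^nu_*(x)+O(r^n).
$$
\end{thm}

\begin{proof}
We use a standard remark. Let $K$ be a compact operator and let $u_n$ be a bounded sequence with $u_{n+1}=Ku_n+O(\varrho^n)$, $\varrho<1$. If $K$ has no eigenvalue with $\varrho\le|z|\le1$, then $u_n=O(\varrho^n)$. If it has just one, $z_0$, which is simple and satisfies $\varrho<|z_0|<1$, then $u_n$ is $z_0^n$ times an eigenvector, up to $O(\varrho^n)$. To see this, split off the spectral subspaces, and solve the recursion backwards in the expanding one.

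Let $u_n=f^0_n-g$ and $E=g-xg'$. By (\ref{oneD}),
$$u_{n+1}=\LL u_n+O(\|u_n\|^2+t_n),$$
where $\LL$ is the compact operator
$$
\LL u=Lu-\la^{-1}u(1)E,\qquad Lu(x)=\la^{-1}\big(u(g(\la x))+g'(g(\la x))\,u(\la x)\big).
$$
The subspace $u(0)=u'(0)=u'''(0)=0$ is $\LL$-invariant. By normality, $u_n$ lies within $O(t_n)$ of it. Let $u$ be an eigenvector in this subspace, with eigenvalue $|z|\ge r$. If the odd part of $u$ were nonzero, with leading term $x^j$, $j\ge5$, we would have $z=\la^{j-2}$, so $|z|<r$. Thus $u$ is even, and $u=V\circ g$ with $V$ analytic on $I$. Now $L(V\circ g)=(L_{-1}V)\circ g$, $LE=E$, and $E(0)\ne0=u(0)$. So $z$ is an eigenvalue of $L_{-1}$ modulo its eigenvector of eigenvalue $1$. By Proposition \ref{gap}, $z=\delta$. The remark now improves any bound $u_n=O(\varrho^n)$ to $O(\max(\varrho^2,r)^n)$. After finitely many steps $u_n=O(r^n)$.

It follows that $\phi^n_v$, $\phi^n_c$ and $\Theta_n$ are within $O(r^n)$ of
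$$
\phi_v=(\psi(x),\la y),\qquad \phi_c=(\la x,\psi(x)),\qquad \Theta=\ln\frac{\psi'}{\psi'\circ g}.
$$
Let $Ku=u\circ\phi_v+u\circ\phi_c$. The identities $v_*\circ\psi=\sigma^2v_*$, $g\circ\psi=\la x$ and $g(\la x)=\psi(g(x))$ give $\ln a_*=K\ln a_*+\Theta$. So, by (\ref{ell}), the bounded sequence $\ell_n-\ln a_*$ solves $u_{n+1}=Ku_n+O(r^n)$. By normality it lies within $O(t_n)$ of the invariant subspace $\di_yu(\tau)=0$. On functions of $x$ alone, $K=L_0$. On the quotient by these functions, $K$ acts by $\di_yu\mapsto\la\,(\di_yu)\circ\phi_v$. Since $\di_yu(\tau)=0$, this action has spectral radius $\sigma^2<r$. Proposition \ref{gap} and the remark finish the proof.
\end{proof}

Define $A_n=\di_xX_n$ and $B_n=t_n^{-1}\di_yX_n=A_n\exp(\ell_n\circ\phi^n_v)$. Then
\begin{equation}\label{Dphi}
D\phi^n_v=\begin{pmatrix}A_n&t_nB_n\\0&\la_n\end{pmatrix},\qquad
D\phi^n_c=\begin{pmatrix}\la_n&0\\A_n&t_nB_n\end{pmatrix}.
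\end{equation}
The limits of the coefficients are
$$
A_*(x)=\psi'(x),\qquad B_*(x)=\psi'(x)\,a_*(\psi(x))=\sigma^2\,\frac{v_*'(x)}{v_*'(\la x)}.
$$
Note that $A_*(1)=B_*(0)=\sigma^2$. On $[0,1]$ we have $1.251<|G'|<1.528$, so $0.1306<B_*<0.196$ on $I$. Also $\sigma^2\le A_*<0.191$ on $I$, by the first table of the appendix.

\begin{cor}\label{AB}
In a normal tower, $\la_n-\la$ and $A_n-A_*$ are $O(r^n)$, and $B_n-B_*=O(\theta^n)$, together with their derivatives. Moreover,
$$
|\di_yA_n|\lesssim t_n,\qquad |\di_yB_n(z)|\lesssim\theta^n|z-\tau|+t_n .
$$
\end{cor}

\begin{proof}
Only the last bound needs comment. Normality gives $\di_yB_n(\tau)=O(t_n)$, and the second derivatives of $B_n-B_*(x)$ are $O(\theta^n)$.
\end{proof}

\section{The geometry of chords}\label{secchords}

Fix a normal tower and a large level $k_0$. For $k\ge k_0$ we may assume that, on the convex hull of $\OO_{k+1}$,
$$
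0.15\le A_k\le0.2,\qquad 0.13\le B_k\le0.2,\qquad 0.39\le|\la_k|\le0.41 .
$$
The constants below do not change when $k_0$ is increased. We put
$$
\alpha=\alpha_*,\qquad \beta=0.7,\qquad \varkappa=(\beta-\alpha)/2>0,\qquad \eps_k=t_k^{\varkappa}.
$$
Thus $\theta=\sigma^{1+\alpha}$.

Let $p\ne q$ be points of $\OO_{k_0}$ whose addresses share the letters $w_{k_0},\dots,w_{n-1}$ and differ at level $n$. For $k_0\le k\le n$ let $p_k,q_k\in\OO_k$ be the corresponding points, so that $p_k=\phi^k_{w_k}(p_{k+1})$. Write
$$
q_k-p_k=(\xi_k,\eta_k),\qquad m_k=|\xi_k|+t_k|\eta_k|,\qquad \rho_k=\max(|p_k-\tau|,|q_k-\tau|).
$$
We call $k<n$ a \emph{$v$-step} or a \emph{$c$-step} according to $w_k$. Let $A$ and $B$ be the averages of $A_k$ and $B_k$ over the segment $[p_{k+1},q_{k+1}]$. By (\ref{Dphi}),
\begin{equation}\label{chord}
\begin{aligned}
v\text{-step:}&\quad \xi_k=A\xi_{k+1}+t_kB\eta_{k+1},&\quad \eta_k&=\la_k\eta_{k+1};\\
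c\text{-step:}&\quad \xi_k=\la_k\xi_{k+1},&\quad \eta_k&=A\xi_{k+1}+t_kB\eta_{k+1}.
\end{aligned}
\end{equation}
The sums here may cancel, which is the source of unbounded geometry. The weighted length $m_k$ is insensitive to this. We will measure errors with the three gauges
$$
G_k=m_k^\beta+\eps_km_k^\alpha,\qquad G^x_k=|\xi_k|^\alpha+\eps_km_k^\alpha,\qquad G^y_k=|\eta_k|^\alpha+\eps_km_k^\alpha .
$$

\begin{lem}\label{geom}
The following estimates hold.
\begin{enumerate}
\item $|\xi_n|\asymp|\eta_n|\asymp1$.
\item $m_k\ge m_{k+1}/8$, and $m_k\ge0.15\,m_{k+1}$ at a $v$-step.
\item $t_k|\eta_{k+1}|\lesssim\theta^km_{k+1}^\beta$ and $\rho_k|\eta_k|\lesssim m_k^\beta$.
\item $m_k^\beta\lesssim2^{-\varkappa(n-k)}\min(G^x_k,G^y_k)$. In particular $G_k\lesssim\min(G^x_k,G^y_k)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The intervals $\la I$ and $\psi(I)$ are disjoint. So the two halves of $\OO_n$ are separated in both coordinates.

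(2) At a $v$-step, $m_k\ge A|\xi_{k+1}|+(|\la_k|-B)t_k|\eta_{k+1}|$. At a $c$-step, $m_k\ge(|\la_k|-t_kA)|\xi_{k+1}|+Bt_{k+1}|\eta_{k+1}|$.

(3) We first show that $|\eta_k|\lesssim m_k^{0.45}$. The ratio $|\eta_k|/m_k^{0.45}$ is bounded at level $n$. It does not increase at a $v$-step, because $0.41<0.15^{0.45}$. After a $c$-step it is bounded, because
$$t_k|\eta_{k+1}|=(t_{k+1}|\eta_{k+1}|)^{1/2}|\eta_{k+1}|^{1/2}\lesssim m_{k+1}^{1/2}.$$
Consequently
$$
t_k|\eta_{k+1}|=t_k^{0.08}\,(t_{k+1}|\eta_{k+1}|)^{0.46}\,|\eta_{k+1}|^{0.54}\lesssim t_k^{0.08}\,m_{k+1}^{0.703},
$$
which gives the first bound. By this bound, $\rho_k|\eta_k|/m_k^\beta$ is bounded after a $c$-step. It is bounded at level $n$, and it does not increase at a $v$-step, because $0.41^2<0.15^\beta$.

(4) Every $(x,y)\in\OO_k$ satisfies $x=f^0_k(y)+O(t_k)$. So $m_k\lesssim|\eta_k|+t_k$. If $t_k\le|\eta_k|$, then $m_k^{\alpha+\varkappa}\lesssim|\eta_k|^\alpha$. Otherwise $m_k^{\alpha+\varkappa}\lesssim\eps_km_k^\alpha$. Thus $m_k^{\alpha+\varkappa}\lesssim G^y_k$. The same argument applies to $G^x_k$, since $m_k\lesssim|\xi_k|+t_k$. Finally, $\beta=\alpha+2\varkappa$ and $m_k\lesssim2^{-(n-k)}$.
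\end{proof}

\section{The average Jacobian as a complete smooth invariant}\label{secrigid}

\begin{thm}\label{main}
For $F,\tl F\in\II$ the following are equivalent.
\begin{enumerate}
\item $b_F=b_{\tl F}$.
\item The conjugation $h:\OO_F\to\OO_{\tl F}$ extends to a $C^{1+\alpha_*}$ diffeomorphism between neighborhoods of the two Cantor sets.
\item Some conjugation $\OO_F\to\OO_{\tl F}$ extends to a $C^1$ diffeomorphism between neighborhoods.
\end{enumerate}
\end{thm}

\begin{cor}\label{top}
If $F,\tl F\in\II$ are topologically conjugate, then the restriction of the conjugation to $\OO_F$ extends to a $C^{1+\alpha_*}$ diffeomorphism between neighborhoods of $\OO_F$ and $\OO_{\tl F}$.
\end{cor}

\begin{proof}
By (P4), $b_F=b_{\tl F}$ and the conjugation maps $\tau_F$ to some $\tl F^j(\tau_{\tl F})$. By minimality it equals $\tl F^j\circ h$ on $\OO_F$.
\end{proof}

\begin{rem}
Each small $b>0$ is the Jacobian of an infinitely renormalizable member of the H\'enon family itself \cite[\S4]{CLM}. So these maps are smooth models for all attractors with small average Jacobian. The theorem also shows that the Hausdorff dimension of $\OO_F$ depends on $b_F$ only.
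\end{rem}

We begin with the construction of the derivative. Assume that $b_F=b_{\tl F}$, and take normal towers of $F$ and $\tl F$. They have the same $t_k$, which is the only use of the hypothesis. Let $h_k:\OO_k\to\tl\OO_k$ be the map which preserves addresses. The branches of the two towers are contractions and differ by $O(r^k)$. Hence
\begin{equation}\label{hclose}
h_k=\id+O(r^k).
\end{equation}

Identify a vector $u=(a,e,s,d)$ at level $k$ with the matrix
$$M=\begin{pmatrix}a&t_ke\\ s&d\end{pmatrix},$$
and let $\one=(1,0,0,1)$. Let $D$ and $\tl D$ be matrices of the form (\ref{Dphi}) at level $k$, with the same letter and with coefficients $\pi=(\la,A,B)$ and $\tl\pi=(\tl\la,\tl A,\tl B)$. In the next two displays $\la$ stands for $\la_k$, and $t=t_k$. The map $M\mapsto\tl DMD^{-1}$, from level $k+1$ to level $k$, is a linear map $T_k:u\mapsto u'$. At a $v$-step it is
\begin{equation}\label{Tv}
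\begin{aligned}
a'&=\frac{\tl Aa+t\tl Bs}{A},\qquad d'=\frac{\tl\la}{\la}\Big(d-\frac{tB}{A}s\Big),\qquad s'=\frac{\tl\la}{A}\,s,\\
e'&=\frac1\la\Big(\tl Bd-\frac{\tl AB}{A}a+t\tl Ae-\frac{tB\tl B}{A}s\Big),
\end{aligned}
\end{equation}
and at a $c$-step it is
\begin{equation}\label{Tc}
\begin{aligned}
d'&=\frac{\tl Bd+t\tl Ae}{B},\qquad a'=\frac{\tl\la}{\la}\Big(a-\frac{tA}{B}e\Big),\qquad e'=\frac{\tl\la}{B}\,e,\\
s'&=\frac1\la\Big(\tl Aa-\frac{A\tl B}{B}d+t\tl Bs-\frac{tA\tl A}{B}e\Big).
\end{aligned}
\end{equation}
No negative power of $t$ occurs in these formulas.

We make two kinds of choices for the coefficients. For a \emph{point} $p$, we evaluate them at $p_{k+1}$ and $h_{k+1}(p_{k+1})$. For a \emph{chord} $(p,q)$ and $k<n$, we average them over $[p_{k+1},q_{k+1}]$ and over $[h_{k+1}(p_{k+1}),h_{k+1}(q_{k+1})]$. In both cases $\tl\pi-\pi=O(\theta^k)$, by Corollary \ref{AB} and (\ref{hclose}).

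Suppose that $w_k=w_{k+1}=\dots=w_{k+j}$. Then the points at level $k+1$ are within $O(2^{-j})$ of $\tau$ if the letter is $v$, and of the line $x=0$ if it is $c$. Since $A_*(1)=B_*(0)=\sigma^2$, the multiplier of $s$ in (\ref{Tv}), or of $e$ in (\ref{Tc}), has modulus
\begin{equation}\label{mult}
\sigma^{-1}\big(1+O(\theta^k+2^{-j})\big).
\end{equation}
Along a \emph{run} of equal letters, the product of the factors in parentheses is bounded away from $0$ and $\infty$.

\begin{lem}\label{prod}
For both kinds of choices, $\|T_k\cdots T_{l-1}\|\lesssim\sigma^{-(l-k)}$ and $T_k\one=\one+O(\theta^k)$.
\end{lem}

\begin{proof}
First omit the terms that contain $t$. Then $a$ and $d$ are multiplied by $1+O(\theta^k)$ at each step. The entry $s$ is replaced by $O(|a|+|d|)$ at each $c$-step, and is multiplied by (\ref{mult}) at each $v$-step. The entry $e$ behaves in the same way, with the letters exchanged. This gives the bound for the simplified maps. Restoring the omitted terms costs a factor $\prod(1+Ct_i)<\infty$. The second statement holds because $T_k\one=\one$ when $\tl\pi=\pi$.
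\end{proof}

Since $\theta<\sigma$, for every point $p$ the limit
$$
u_k(p)=\lim_{l\to\infty}T_k\cdots T_{l-1}\one=\one+\sum_{l\ge k}T_k\cdots T_{l-1}(T_l\one-\one)
$$
exists. It satisfies $u_k(p)=T_ku_{k+1}(p)$ and $u_k(p)=\one+O(\theta^k)$. Let $M(p)$ be the matrix of $u_{k_0}(p)$. It is invertible if $k_0$ is large.

For a chord $(p,q)$, mark the data of its $h$-image with a tilde. Start from
$$u_n(p,q)=(\tl\xi_n/\xi_n,\,0,\,0,\,\tl\eta_n/\eta_n),$$
which is $\one+O(\theta^n)$ by Lemma \ref{geom}(1) and (\ref{hclose}). Define $u_k(p,q)=T_ku_{k+1}(p,q)$, using the chord coefficients. Again $u_k(p,q)=\one+O(\theta^k)$. By (\ref{chord}), the matrix of $u_k(p,q)$ maps $(\xi_k,\eta_k)$ exactly to $(\tl\xi_k,\tl\eta_k)$. In particular,
\begin{equation}\label{tilde}
|\tl\xi_k-\xi_k|\lesssim\theta^km_k,\qquad \tl m_k\lesssim m_k .
\end{equation}
Let $M(p,q)$ be the matrix of $u_{k_0}(p,q)$.

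\begin{prop}\label{holder}
If $k_0$ is large enough, then for all $p\ne q$ in $\OO_{k_0}$,
$$
\|M(q)-M(p)\|+\|M(p,q)-M(p)\|\lesssim|p-q|^{\alpha}.
$$
\end{prop}

\begin{proof}
Let $u'_k$ stand for $u_k(q)$ or for $u_k(p,q)$, and mark its coefficients and its maps with a prime. Unprimed objects belong to the point $p$. Write
$$\Delta_k=u'_k-u_k(p)=(\Delta a_k,\Delta e_k,\Delta s_k,\Delta d_k).$$
Then $\Delta_n=O(\theta^n)$. We claim that for $k<n$,
\begin{equation}\label{diff}
\Delta_k=T'_k\Delta_{k+1}+O(\theta^km_k^\beta).
\end{equation}

The error term is $(T'_k-T_k)u_{k+1}(p)$. The expression $Tu-\one$ is a smooth function of $\pi$, $\tl\pi-\pi$ and $u-\one$, and it vanishes when the last two arguments do. These two arguments are $O(\theta^k)$. So the error is
$$
O\big(\theta^k|\pi'-\pi|+|(\tl\pi'-\tl\pi)-(\pi'-\pi)|\big).
$$
Let $x$ be the first coordinate of $p_{k+1}$, and let $z=p_{k+1}+\varsigma(q_{k+1}-p_{k+1})$ with $0\le\varsigma\le1$. By Corollary \ref{AB} and Lemma \ref{geom}(3),
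$$
B_k(z)-B_k(p_{k+1})=B_*(x+\varsigma\xi_{k+1})-B_*(x)+O(\theta^km_{k+1}^\beta).
$$
The same formula holds in the other tower, where $\tl m_{k+1}\lesssim m_{k+1}$. By (\ref{hclose}) and (\ref{tilde}), the $B_*$-terms of the two towers differ by $O(\theta^km_{k+1})$. The coefficient $A$ is treated in the same way. Since $m_{k+1}\le8m_k$, this proves (\ref{diff}).

Now put
$$
P_k=\frac{|\Delta a_k|+|\Delta d_k|}{\theta^kG_k},\qquad
E_k=\frac{|\Delta e_k|}{\theta^kG^x_k},\qquad
S_k=\frac{|\Delta s_k|}{\theta^kG^y_k},
$$
and let $Z$ be the largest of these numbers over $k_0\le k\le n$. At level $n$ they are $O(1)$.

Consider first the terms of (\ref{Tv}) and (\ref{Tc}) that contain $t$. Note that $1-\alpha\ge2\varkappa$, and that $\eps_km_k^\alpha$ is below each of the three gauges. We have
$$t_k|\Delta e_{k+1}|\lesssim Z\theta^k\,t_km_k^\alpha,\qquad
t_k|\Delta s_{k+1}|\lesssim Z\theta^k\big(t_k^{1-\alpha}(t_k|\eta_{k+1}|)^\alpha+t_km_k^\alpha\big).$$
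At a $v$-step, $t_k|\eta_{k+1}|\lesssim m_k$. At a $c$-step, $t_k|\eta_{k+1}|\lesssim|\eta_k|+m_k$, and $t\,\Delta s$ enters only the $s$-component. Thus all these terms contribute $O(\eps_kZ)$ to $P_k$, $E_k$ and $S_k$.

By Lemma \ref{geom}(2), $G_{k+1}\le8^\beta G_k$, and $8^\beta\theta<0.97$. Hence
$$
P_k\le0.98\,P_{k+1}+C(1+\eps_kZ),
$$
so that $P_k\lesssim1+\eps_{k_0}Z$ for all $k$.

At a $c$-step, $\Delta s_k$ is controlled by $\Delta a_{k+1}$ and $\Delta d_{k+1}$. Lemma \ref{geom}(4) then gives $S_k\lesssim1+\eps_{k_0}Z$. At a $v$-step we have $\theta/\sigma=\sigma^\alpha$, $\eta_k=\la_k\eta_{k+1}$ and $\eps_{k+1}=\eps_k^2$. Therefore $(\theta/\sigma)G^y_{k+1}\le(1+O(\theta^k))G^y_k$. By (\ref{mult}), (\ref{diff}) and Lemma \ref{geom}(4),
$$
S_k\le\big(1+O(\theta^k+2^{-j})\big)S_{k+1}+C\,2^{-\varkappa(n-k)},
$$
where $j$ is the position of $k$ in its run. Summing along the run shows that $S_k\lesssim1+\eps_{k_0}Z$ for all $k$. The same bound holds for $E_k$: exchange the letters, and use that $\xi_k=\la_k\xi_{k+1}$ at a $c$-step.

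We have shown that $Z\le C(1+\eps_{k_0}Z)$, with $C$ independent of $p$, $q$ and $k_0$. So $Z\le2C$ if $k_0$ is large. At level $k_0$ all three gauges are $\lesssim|p-q|^\alpha$.
\end{proof}

The set $\OO_F$ is thin, so we must check that it determines derivatives.

\begin{lem}\label{unique}
If two $C^1$ maps agree on $\OO_F$, then so do their derivatives.
\end{lem}

\begin{proof}
For $z\in\OO_F$ let $\Sigma_z$ be the set of limit directions of chords of $\OO_F$ whose endpoints tend to $z$. These sets are nonempty and $DF$-invariant, and their graph is closed. If each of them were a single direction, they would form a continuous invariant line field, contrary to (P3). So $\Sigma_z$ spans the plane at some point $z$, and hence along its dense orbit. The two derivatives agree on every $\Sigma_z$, and they are continuous.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}.}
Assume (1). Since $h_{k_0}(q)-h_{k_0}(p)=M(p,q)(q-p)$, Proposition \ref{holder} shows that $M$ is $\alpha$-H\"older and
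$$
|h_{k_0}(q)-h_{k_0}(p)-M(p)(q-p)|\lesssim|p-q|^{1+\alpha}.
$$
By the Whitney extension theorem \cite[Chapter VI]{St}, $h_{k_0}$ extends to a $C^{1+\alpha}$ map whose derivative on $\OO_{k_0}$ is $M$. Let $\Phi$ and $\tl\Phi$ be the analytic conjugations from $F_{k_0}$ and $\tl F_{k_0}$ to $F^{2^{k_0}}$ and $\tl F^{2^{k_0}}$. The set $\OO_F$ is the disjoint union of the compact sets $F^i(\Phi(\OO_{k_0}))$, $0\le i<2^{k_0}$. On the $i$th of them,
$$
h=\tl F^i\circ\tl\Phi\circ h_{k_0}\circ\Phi^{-1}\circ F^{-i}.
$$
This extends $h$ to a $C^{1+\alpha}$ map which is injective on $\OO_F$ and has invertible derivative there. Such a map is a diffeomorphism near $\OO_F$. This proves (2).

Clearly (2) implies (3). Assume (3), and let $\bar h$ be the extension. By Lemma \ref{unique}, $D(\bar h\circ F)=D(\tl F\circ\bar h)$ on $\OO_F$. Take the logarithm of the absolute value of the determinant and integrate with respect to $\mu$. This gives $b_F=b_{\tl F}$.
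\qed

\section{The optimal exponent}\label{secopt}

\begin{thm}\label{opt}
There are $F,\tl F\in\II$, arbitrarily close to $F_*$, such that $b_F=b_{\tl F}$ and $h$ has no $C^{1+\alpha'}$ extension for any $\alpha'>\alpha_*$.
\end{thm}

The obstruction is the coefficient $\gamma$ of Theorem \ref{rate}.

\begin{lem}\label{obstr}
Suppose that $b_F=b_{\tl F}$, and that $F$ and $\tl F$ have normal towers with $\gamma\ne\tl\gamma$. Then $h$ has no $C^{1+\alpha'}$ extension with $\alpha'>\alpha_*$.
\end{lem}

\begin{proof}
By Lemma \ref{unique} it suffices to show that $M$ is not $\alpha'$-H\"older. At a point of level $k+1$ with first coordinate $x$, Theorem \ref{rate} and (\ref{hclose}) show that $\tl\la_k/\la_k$ and $\tl A/A$ are $1+O(r^k)$, while
$$
\tl B/B=1+(\tl\gamma-\gamma)(-\theta)^ku_*(\psi(x))+O(r^k).
$$
At the point $\tau$, whose address is $v^\infty$, (\ref{Tv}) gives $s=0$ and $a,d=1+O(r^k)$ at every level $k$.

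The function $u_*$ is holomorphic and nonzero, so there is a least $i\ge0$ with $u_*(\psi(\la^i))\ne0$. The point of $\OO_k$ with address $c^jv^\infty$ has first coordinate $\la^j+O(r^k)$. By (\ref{Tc}) and the choice of $i$, we still have $a,d=1+O(r^k)$ at the address $c^iv^\infty$. One more application of (\ref{Tc}) gives $|s|\asymp\theta^k$ at the point of $\OO_k$ with address $c^{i+1}v^\infty$, for large $k$.

Let $z_k\in\OO_{k_0}$ have the address $v^{k-k_0}c^{i+1}v^\infty$. By (\ref{mult}), the lower left entry of $M(z_k)$ has modulus $\asymp(\theta/\sigma)^k=\sigma^{\alpha_*k}$. That of $M(\tau)$ is $0$, and $|z_k-\tau|\lesssim\sigma^k$.
\end{proof}

\noindent{\it Proof of Theorem \ref{opt}.}
Let $K$ be the operator from the proof of Theorem \ref{rate}, and let $u\mapsto\varpi(u)u_*$ be its spectral projection for $-\theta$. The functional $\varpi$ vanishes on constants. Choose a real polynomial $\varphi(x)$ with $\varpi(\varphi)\ne0$. For $j=0,1$ and small $b>0$, consider
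$$
F_{b,j}(x,y)=\big(f(x)-be^{j\varphi(x)}y,\;x\big).
$$
Let $f$ vary in a line of polynomial perturbations of $g$ transverse to the stable manifold. By (P1) we can choose $f=f_{b,j}$, tending to $g$ as $b\to0$, so that $F_{b,j}\in\II$. The average Jacobian of $F_{b,0}$ is $b$, and that of $F_{b,1}$ is comparable to $b$.

We follow the preceding proofs as $b\to0$. Below, $o(1)$ is uniform in $n$. The maps lie in the local stable manifold and tend to $F_*$. So their towers start at $n_0=0$, and $\|f_n-g\|=o(1)\varrho^n$ for a fixed $\varrho<1$. Also $t_n=o(1)r^n$. The function $\ell_0=j\varphi+\mathrm{const}+o(1)$ is bounded, so the $\ell_n$ are bounded uniformly in $b$ by the proof of Lemma \ref{jac}. Since $\omega_0=o(1)$, we get $\omega_\infty=o(1)$. Hence $c_1,c_2=o(1)$ and $Q_n=\id+o(1)\sigma^n$ in Proposition \ref{normal}, and the normal towers have all the properties just listed.

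The first part of the proof of Theorem \ref{rate} now gives $\|f_n-g\|=o(1)r^n$. So the error in the recursion for $\ell_n-\ln a_*$ is $o(1)r^n$. Applying $\varpi$ and using $r<\theta$, we obtain
$$
\gamma=\varpi(j\varphi-\ln a_*)+o(1).
$$
Take $F=F_{b,1}$ and $\tl F=F_{b_F,0}$. Their average Jacobians agree, and $\gamma-\tl\gamma\to\varpi(\varphi)\ne0$ as $b\to0$. Lemma \ref{obstr} applies.
\qed

\section*{Appendix: The spectral estimate}

We prove Proposition \ref{gap}. Lanford \cite{La} gives an explicit even polynomial of degree $80$,
\begin{multline*}
1-1.527632997x^2+0.104815195x^4+0.026705671x^6-0.003527410x^8\\
+0.000081601x^{10}+0.000025285x^{12}-0.000002556x^{14}-\dots,
\end{multline*}
which differs from $g$ by less than $10^{-12}$ on the disc $|x|\le1.4$ (see also \cite[Proposition 6.1]{DS}). It therefore gives the first six derivatives of $g$ on $[0,1]$ to within $10^{-6}$. This is the only numerical input. Values below are rounded, and bounds are rounded up.

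\smallskip\noindent\emph{Derivatives of the branches.}
Let $w=\psi(x)\in\psi(I)=[0.7589\ldots,1]$. Consider the functions of $w$
$$
p=\la/g'=\psi'(x),\qquad N=g''/g',\qquad S=N'-N^2/2 .
$$
We have $d/dx=p\,d/dw$ and $p'=-Np$. The first three $x$-derivatives of $V\circ\psi/\psi'$ are
$$
V'+NV,\qquad p\,(V''+NV'+N'V),\qquad p^2(V'''+2SV'+S'V),
$$
where all functions are evaluated at $w$. The fourth derivatives that we need are
\begin{align}
(V\circ\psi/\psi')''''&=p^3\big(V''''-2NV'''+2SV''\notag\\
&\qquad\quad+(3S'-4NS)V'+(S''-2NS')V\big),\tag{A.1}\\
(V\circ\psi)''''&=p^4\big(V''''-6NV'''+(9N^2-4S)V''\notag\\
&\qquad\quad+(6NS-3N^3-S')V'\big).\tag{A.2}
\end{align}
Here are the values at four nodes. The second node is $x_0=\psi(0)$.
$$
\begin{array}{c|ccccc}
w&p&N&-S&S'&-S''\\\hline
0.75892&0.19034&1.0013&2.9438&5.827&29.56\\
0.83237&0.17797&0.8298&2.5876&3.967&21.79\\
0.9&0.16911&0.6821&2.3655&2.649&17.54\\
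1&0.15963&0.4729&2.1819&1.073&14.54
\end{array}
$$
All five functions are positive and decreasing on $\psi(I)$. Indeed, $S=-\frac32w^{-2}+4w^2S_G(w^2)$, where $S_G$ is the Schwarzian derivative of $G$. The coefficients above show that the first three derivatives of $S_G$ are less than $0.1$ in modulus on $[0.57,1]$. So
$$
S'''=36w^{-5}+96wS_G'+144w^3S_G''+32w^5S_G'''>0,
$$
and the claim follows by successive integration from the values in the table. Consequently each coefficient in (A.1) and (A.2), including the power of $p$, has constant sign and decreasing modulus.

\smallskip\noindent\emph{Reduction to a matrix.}
Let $L=L_j$, and let $L^vV=(\psi')^j\,V\circ\psi$ be its second summand. For $j=0$ we work modulo the constants, which have eigenvalue $2$. Write $V=P+R$, where $P=\Pi V$ is the cubic Taylor polynomial at $0$. The first summand of $L$ preserves this splitting. In block form,
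$$L=\begin{pmatrix}\mathsf M&\mathsf B\\ \mathsf C&\mathsf D\end{pmatrix}.$$
In the bases $1,x,x^2,x^3$ for $j=-1$ and $x,x^2,x^3$ for $j=0$, the matrices $\mathsf M$ are
$$
\begin{pmatrix}
3.1159&4.6769&3.8929&3.2403\\
0.8298&2.6907&2.2396&2.5570\\
-0.1996&-0.0923&-0.2369&0.4828\\
0.0209&-0.0099&-0.0310&0.1466
\end{pmatrix}
$$
and
$$
\begin{pmatrix}
-0.22156&0.29628&0.36992\\
-0.01314&0.16943&0.05178\\
0.00340&0.00099&-0.06275
\end{pmatrix}.
$$
Let $z_i$ be their eigenvalues, $P_i$ the eigenvectors, and $\pi_i$ the dual functionals. Put $I^-=[\la,0]$, $I^+=[0,1]$ and $m^\pm(R)=\sup_{I^\pm}|R''''|$. We need constants such that
$$
|\pi_i\mathsf BR|\le b_i\,m^+(R),\qquad m^\pm(L^vP_i)\le c_i^\pm,\qquad m^\pm(L^vR)\le d^\pm m^+(R).
$$
The following values are admissible.
$$
\begin{array}{c|r|l|c|c|c}
j&z_i\ \ &\qquad\qquad\qquad P_i&b_i&c_i^-&c_i^+\\\hline
-1&4.676&1+0.370x-0.047x^2+0.004x^3&0.25&0.33&0.19\\
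&0.985&1-0.378x-0.121x^2+0.034x^3&0.14&0.30&0.17\\
&-0.107&-0.030-0.875x+x^2+0.091x^3&0.027&0.15&0.08\\
&0.161&1.248-2.441x+1.153x^2+x^3&0.0038&0.44&0.30\\\hline
0&-0.2188&x+0.037x^2-0.022x^3&0.014&0.039&0.039\\
&0.1599&0.793x+x^2+0.017x^3&0.004&0.16&0.16\\
&-0.0559&2.035x-0.111x^2+x^3&0.0006&0.38&0.38
\end{array}
$$
For $j=-1$ we can take $d^-=0.04$ and $d^+=0.031$. For $j=0$ we can take $d^\pm=0.03$.

These bounds are obtained as follows. Taylor's formula reads
$$R(w)=\tfrac16\int_0^w(w-u)^3R''''(u)\,du .$$
The polynomial $\mathsf BR$ depends only on the $3$-jet of $R$ at $x_0$. So $b_i$ is a bound for
$$\tfrac16\int_0^{x_0}\big|\pi_i\,\Pi L^v(x-u)^3\big|\,du,$$
the integral of the modulus of an explicit cubic in $u$.

For $c_i^\pm$ with $j=-1$, consider the three intervals between the nodes. The first corresponds to $I^-$ and the other two to $I^+$. On each of them the coefficients of (A.1), the $P_i$ and their derivatives are monotone. Enclose each factor between its values at the endpoints, and add the terms with their signs.

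For $d^\pm$ with $j=-1$, insert Taylor's formula into (A.1). The resulting kernel is the difference of the $V'$-term and the sum of the other three lower order terms. On each of the three intervals, the bound for this sum exceeds the bound for the $V'$-term. Integrate the larger bound and add $p^3$.

For $j=0$ it is enough to add absolute values in (A.2), with the coefficients taken at the first node.

\smallskip\noindent\emph{Counting eigenvalues.}
Give the remainders the norm $\max(m^+,0.8\,m^-)$. Replace $\mathsf B$ by $\epsilon\mathsf B$, where $0\le\epsilon\le1$. If $z$ is not one of the $z_i$, then $z$ is a regular value of the resulting operator provided that
$$\mathsf T=\mathsf D+\epsilon\,\mathsf C(z-\mathsf M)^{-1}\mathsf B$$
has norm less than $|z|$. Multiplication by $\la$ maps $I^\pm$ into $I^\mp$. Hence
$$
\|\mathsf T\|\le\max\big(1.25\,\sigma^{4+j}+\Gamma^+,\ 0.8\,(\sigma^{4+j}+\Gamma^-)\big),\qquad
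\Gamma^\pm=d^\pm+\sum_i\frac{b_ic_i^\pm}{|z-z_i|}.
$$
For $j=-1$ and $|z|=0.213$, the distances $|z-z_i|$ exceed $4.4$, $0.77$, $0.105$ and $0.05$. So $\Gamma^-<0.19$ and $\Gamma^+<0.12$. For $j=0$ and $|z|=0.213$ or $0.225$, the distances exceed $0.005$, $0.05$ and $0.15$. So $\Gamma^\pm<0.16$. In all cases $\|\mathsf T\|<0.21$.

Thus no spectrum meets these circles as $\epsilon$ varies, and the rank of the spectral projection for the exterior of each circle is constant. For $\epsilon=0$ the operator is block triangular and $\|\mathsf D\|<0.21$. So this rank is the number of $z_i$ outside the circle.

For $L_{-1}$ the rank is two. It is accounted for by the eigenvalue $1$, which comes from the function $E$ of \S\ref{secrate}, and by $\delta$ \cite{La}. For $L_0$ modulo constants, there is one simple eigenvalue in $0.213<|z|<0.225$ and there is none beyond. By symmetry it stays real as $\epsilon$ varies, so it is negative. \qed

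\section*{Appendix: Open Problems}

The proofs use the strong dissipation only to produce a tower. The following questions are not addressed here.

\medskip\noindent\underline{Problem I:}
Does Jacobian rigidity hold for the other stationary combinatorics, studied in \cite{H}? The analogue of the inequality $\theta<\sigma$ need not hold for them. A rough estimate, which is not a proof, suggests that it fails for period tripling.

\medskip\noindent\underline{Problem II:}
How many derivatives are needed for Theorem \ref{main}? A natural setting is the class of unicritical diffeomorphisms of \cite{CLPY}.

\section*{Nomenclature}
\begin{itemize}
\item[$\alpha_*$] the optimal exponent, $\sigma^{1+\alpha_*}=\theta$, \S\ref{secrate}
\item[$A_n,B_n$] coefficients of the derivatives of the branches, (\ref{Dphi})
\item[$b_F,t_n$] average Jacobian, and $b_F^{2^n}$, \S\ref{prelim}
\item[$g,\psi$] unimodal fixed point, and its rescaled inverse branch, \S\ref{prelim}
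\item[$\gamma$] coefficient of the slowest mode, Theorem \ref{rate}
\item[$\ell_n$] normalized logarithm of the Jacobian, Lemma \ref{jac}
\item[$m_k$] weighted length of a chord, \S\ref{secchords}
\item[$M$] derivative of the conjugation, \S\ref{secrigid}
\item[$\phi^n_v,\phi^n_c$] branches of a tower, \S\ref{prelim}
\item[$\omega_n$] the two removable modes, \S\ref{secnormal}
\end{itemize}

\end{document}
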